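\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\nae}{\textsc{nae-sat}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\artanh}{artanh}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{The $2$-colorability threshold of random $d$-regular\\ $k$-uniform hypergraphs for all $k\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cavity method predicts an explicit degree $d_\star(k)$ at which a random regular $k$-uniform hypergraph ceases to be $2$-colorable and a random regular $k$-\nae{} formula ceases to be satisfiable. Chang, Kolhe and Sohn proved that neither model has solutions above $d_\star(k)$. The matching lower bound was known only for \nae{} with $k$ larger than an unspecified constant, by work of Ding, Sly and Sun.

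We prove the matching lower bound for both models and every $k\ge3$. The proof applies the second moment method to the probability that a random partial assignment extends to a solution. An interpolation bound for two coupled instances reduces this second moment to an explicit function of two real variables.
\end{abstract}

\section{Introduction}
This paper locates the satisfiability transition of two random constraint satisfaction problems for every clause size $k\ge3$. A \emph{$2$-coloring} of a hypergraph assigns $0$ or $1$ to each vertex so that no hyperedge is monochromatic. In $k$-\nae{} each occurrence of a variable may also be negated, and the $k$ resulting values in a clause must not be all equal. We consider uniformly random instances on $n$ variables in which each variable occurs $d$ times. Here $k$ and $d$ are fixed, and $n\to\infty$ with $k\mid nd$.

The one-step replica symmetry breaking (1\textsc{rsb}) prediction \cite{DRZ} for the threshold is expressed through
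\begin{gather}
\Big(\frac{1-2x^{k-1}}{1-x^{k-1}}\Big)^{d-1}=\frac{1-2x}{1-x},\label{eq:BP}\\
\Phi(d,x):=-\log(1-x)-\Big(d-\frac dk-1\Big)\log(1-2x^k)+(d-1)\log(1-x^{k-1}).\notag
\end{gather}
Chang, Kolhe and Sohn \cite[Theorem 1.1]{CKS} proved the following. For real $d$ in an explicit interval, which for $k\ge5$ is $[(2^{k-1}-2)k\log2,\,2^{k-1}k\log2]$, equation \eqref{eq:BP} has a unique solution $x(k,d)\in[\frac12-2^{-k},\frac12]$. The function $\Phi(d,x(k,d))$ has a largest zero $d_\star(k)$ in that interval. For $d>d_\star(k)$, both models have no solution with probability tending to one (w.h.p.). We prove that this bound is sharp.

\begin{thm}\label{thm:main}
Let $k\ge3$ and let $d<d_\star(k)$ be a positive integer. Then w.h.p.\ the random $d$-regular $k$-uniform hypergraph is $2$-colorable, and w.h.p.\ the random $d$-regular $k$-\nae{} instance is satisfiable.
\end{thm}

Thus $d_\star(k)$ is the threshold of both models for all $k\ge3$. For \nae{} with $k\ge k_0$, where $k_0$ is not explicit, this is the theorem of Ding, Sly and Sun \cite{DSS16}. To our knowledge the threshold was not known for any explicit $k$ in either model, nor for any $k$ in the coloring model. Table~\ref{tab:main} lists the first cases.

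\begin{table}[ht]\centering
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}\hline
$k$&3&4&5&6&7&8&9&10\\\hline
$\lceil d_\star(k)\rceil-1$&6&19&52&129&306&704&1591&3542\\\hline
\end{tabular}
\caption{The largest degree covered by Theorem~\ref{thm:main}, from the values in \cite[Table 1]{CKS}.}\label{tab:main}
\end{table}

\begin{remark}
If $d_\star(k)$ is an integer for some $k$, then the single degree $d=d_\star(k)$ is covered by neither bound. For large $k$, the \nae{} instance would then be satisfiable with probability bounded away from $0$ and $1$ \cite{DSS16}.
\end{remark}

\subsection{Related work}
Lower bounds for these problems began with the second moment method for the number of solutions \cite{AM}. This method cannot pass the condensation transition \cite{COZ}. The exact thresholds for large $k$ in \cite{DSS16,COP,DSS22} come from counting \emph{covers}, which are partial assignments representing clusters of solutions.

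For models with independent clauses, a limiting threshold is now known to exist for every $k$. This was proved by Carenini \cite{Car} for $k$-\textsc{sat}, and by Zakharov \cite{Zak} for \nae{} and $2$-coloring. For $k$-\textsc{sat}, Panchenko \cite{Pan} characterizes the threshold by a variational formula over hierarchies of arbitrary depth, and Achlioptas and Vorobyev \cite{AV} bound it from above by the 1\textsc{rsb} value. These results do not give the 1\textsc{rsb} lower bound for small $k$.

Our proof uses several known ideas. The interpolation method is that of \cite{FL,PT}, applied directly to the probability of satisfiability as in \cite{BGT}. Two-replica bounds as a route to lower bounds go back to Talagrand \cite{Tal}, and Huang and Sellke \cite{HS} combine interpolation with the second moment method. We control fluctuations at the maximizer of a perturbed functional, as in Mourrat \cite{Mou}, using identities of Ghirlanda--Guerra type \cite{GG}. Covers with pinned variables are close to the weighted partial assignments of \cite{MMW}. The balancing weights of Section~\ref{sec:second} are in the spirit of \cite{AP}. Section~\ref{sec:switch} is an analogue for regular instances of the deletion estimate of \cite{OAI,Pan}, and it uses the classes of variables with fixed relative values from \cite{Zak}.

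\subsection{Proof methods}
We work in the configuration model $G$. Each vertex has $d$ half-edges, and the $N=nd$ half-edges are split uniformly into $m=N/k$ ordered clauses. Each half-edge carries a literal in $\{0,1\}$. Literals are zero for coloring and independent uniform for \nae. The \emph{value} of a half-edge is the value of its vertex plus its literal, modulo $2$. Since $G$ is simple with probability bounded away from zero, it suffices to prove Theorem~\ref{thm:main} for $G$. Constants $c,C$ may depend on $k$ and $d$.

Let $k'=k/(k-1)$. For a parameter $x\in(0,\frac12)$ put
\begin{gather*}
u=x^{k-1},\quad \ph=1-2x,\quad \theta=\frac u{1-u},\quad \kappa=\frac u{1-2u},\quad \chi=\frac{\ph}{1-x},\\
Q_1=1-2x^k,\quad f=\frac{\ph(1-2u)}{Q_1},\quad \omega=\chi(1-\theta)^{1-d}.
\end{gather*}
Equation \eqref{eq:BP} says that $\omega=1$. We take $\omega<1$, and \emph{pin} each vertex to $0$ with probability $p$ and to $1$ with probability $p$, where $\omega=(1-2p)/(1-p)$. The random variable whose moments we estimate is essentially the probability, given $G$, that the pins extend to a solution.

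Two functions on the triangle $\Delta=\{a,b\ge0:\ a+b\le u\}$ govern the argument. Set
\begin{gather*}
g_+=1-2u+a,\quad g_-=1-2u+b,\quad g_*=1-3u+a+b,\quad g_{**}=1-4u+2a+2b,\\
V_1=2g_+^d+\omega\big(2g_-^d-4g_*^d+g_{**}^d\big),\qquad V_2=2g_+^d+2g_-^d-4\omega g_*^d+\omega^2g_{**}^d,\\
Q=1-4x^k+2a^{k'}+2b^{k'},\qquad
F_1=\log\frac{V_1}{V_1(u,0)}-\frac d{k'}\log\frac Q{Q_1},\qquad
F_2=\log\frac{V_2}{V_1(u,0)^2}-\frac d{k'}\log\frac Q{Q_1^2}.
\end{gather*}
The function $F_1$ describes two instances with the same pins, and $F_2$ describes two instances with independent pins. Direct computation gives $F_1(u,0)=F_2(u^2,u^2)=0$ and
\begin{equation}\label{eq:Phi}
\log V_1(u,0)-\frac d{k'}\log Q_1=\Phi(d,x).
\end{equation}

\begin{defn}\label{def:adm}
Call $x$ \emph{admissible} for $(k,d)$ if $u<\frac14$, $f<0.08$, $\omega<1$, and the following hold.
\begin{itemize}
\item[(A1)] $B:=(k-1)(d-1)\ph(1-x)^{k-2}/(1-2u)<1$.
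\item[(A2)] $F_2<0$ on $\Delta\setminus\{(u^2,u^2)\}$, and its Hessian at $(u^2,u^2)$ is negative definite.
\item[(A3)] Either $F_1<0$ on $\Delta\setminus\{(u,0)\}$, or
\begin{equation}\label{eq:UP}
\frac\ph x\Big[\big(1+\kappa(1-(1-y)^{k-1})\big)^{d-1}-1\Big]<y\qquad\text{for all }y\in(0,1].
\end{equation}
\end{itemize}
\end{defn}

Independently of $G$, draw a sequence of \emph{parity constraints}. Each requires the sum modulo $2$ of two independent uniform vertices to equal a uniform bit. An assignment is \emph{balanced} if each value is taken by at least $0.4N$ half-edges. Let $X_t=X_t(G)$ be the least number of clauses violated by a balanced assignment that obeys the first $t$ parity constraints, with $X_t=\infty$ if there is none. We omit integer parts.

\begin{prop}\label{prop:near}
If an admissible $x$ exists, then there is $\eps\in(0,0.1)$ such that for every $\delta>0$,
\[\P(\text{the first $\eps n$ parity constraints are consistent and }X_{\eps n}>\delta n)\to0.\]
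\end{prop}

\begin{prop}\label{prop:switch}
For $k\ge3$, $\eps>0$ and small $\delta>0$, we have $\P(G\text{ has no solution},\,X_{\eps n}\le\delta n)\le C\delta^{1/3}/\eps$ for large $n$.
\end{prop}

\begin{prop}\label{prop:adm}
For all integers $k\ge3$ and $2\le d<d_\star(k)$ there is an admissible $x$.
\end{prop}

These are proved in Sections~\ref{sec:covers}, \ref{sec:switch} and \ref{sec:adm}. Section~\ref{sec:two} contains the interpolation bound.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $d=1$ is trivial. Otherwise take $\eps$ from Propositions~\ref{prop:adm} and \ref{prop:near}. The first $\eps n$ parity constraints form a forest, and so are consistent, with probability at least $\frac12$. This event is independent of $G$. Hence $\frac12\P(G\text{ has no solution})\le C\delta^{1/3}/\eps+o(1)$. Let $\delta\to0$.
\end{proof}

\section{An interpolation bound for two instances}\label{sec:two}
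We consider two instances with common literals and $j\le m$ common uniformly random clauses. The vertices independently draw pairs $(A,A')$ of allowed sets in $\{0,1\}$. The law of $(A,A')$ is invariant under the simultaneous flip $0\leftrightarrow1$, and both sets are nonempty with positive probability. Each half-edge outside the clauses carries a \emph{label} $\tau=(\ell,\ell')\in\{0,1,\varnothing\}^2$. In the first instance each vertex must take a value in $A$, and a half-edge with $\ell\ne\varnothing$ must take the value $\ell$. The second instance uses $A'$ and $\ell'$.

For $z\in[0,\infty)^9$ give the label $\tau$ weight $z_\tau$. Let $W_j(z)$ be the expected total weight of the labelings for which both instances are satisfiable. Define $\widetilde W_j(z)$ likewise with \emph{nearly satisfiable}, which means satisfiable after deleting at most $dn^{2/3}$ clauses. For one vertex with $d$ labeled half-edges and no clauses, inclusion--exclusion gives the weight
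\begin{equation}\label{eq:Z}
Z(z)=\sum_{\emptyset\ne S,S'\subseteq\{0,1\}}(-1)^{|S|+|S'|}\,\P(S\subseteq A,\,S'\subseteq A')\,g_{S,S'}(z)^d .
\end{equation}
Here $g_{S,S'}(z)$ is the weight of the labels that permit all of $S$ and all of $S'$. For \nae{} one replaces $z$ on the right by its average $\bar z$ under the flip.

For $(a,b)\in\Delta$ let $z(a,b)$ be the probability vector with $z_{00}=z_{11}=a$, $z_{01}=z_{10}=b$ and $z_{i\varnothing}=z_{\varnothing i}=u-a-b$. Put $V(a,b)=Z(z(a,b))$. Identical pins give $V=(1-p)V_1$, and independent pins give $V=(1-p)^2V_2$.

\begin{prop}\label{prop:two}
Let $u<\frac14$, $(a_0,b_0)\in\Delta$ and $z^0=z(a_0,b_0)/Q(a_0,b_0)^{1/k'}$. Uniformly in $j$,
\[\frac1n\log\widetilde W_j(z^0)\le\max_\Delta\Big(\log V-\frac d{k'}\log Q\Big)+o(1).\]
\end{prop}

For a nonnegative array $w=(w_{ii'})_{i,i'\in\{0,1,*\}}$ with total $|w|$, row sums $y_i$ and column sums $y'_i$, put
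\[\cQ(w)=|w|^k-\sum_{i\in\{0,1\}}\big(y_i^k+y_i'^k\big)+\sum_{i,i'\in\{0,1\}}w_{ii'}^k\ \ge0 .\]
Let $\langle w,z\rangle$ be the sum of $w_{ii'}z_{\ell\ell'}$ over all indices with $\{i,\ell\}\ne\{0,1\}$ and $\{i',\ell'\}\ne\{0,1\}$.

\begin{lemma}\label{lem:K}
There is a compact convex set $\cK\subset[0,\infty)^9$ containing $z^0$ such that $\max_\cK Z\le\max_\Delta V/Q^{d/k'}$, and
\begin{equation}\label{eq:supp}
\cQ(w)\le\max_{z\in\cK}\langle w,z\rangle^k\qquad\text{for all }w\ge0.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:interp}
If a compact convex set $\cK\subset[0,\infty)^9$ satisfies \eqref{eq:supp} and contains $z^0$, then $W_j(z^0)\le e^{o(n)}(\max_\cK Z)^n$, uniformly in $j$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
There are $e^{o(n)}$ ways to delete at most $2dn^{2/3}$ clauses. Give their half-edges the label $(\varnothing,\varnothing)$, which has positive weight, and apply the two lemmas.
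\end{proof}

\subsection{Proof of Lemma~\ref{lem:K}}
Let $\cK$ consist of the $z\ge0$ such that
\begin{itemize}
\item[(i)] $\bar z=c\,z(a,b)$ for some $c\ge0$ and $(a,b)\in\Delta$ with $c^{k'}Q(a,b)\le1$;
\item[(ii)] $g_{\{0\},\{0\}}(z)=g_{\{1\},\{1\}}(z)$ and $g_{\{0\},\{1\}}(z)=g_{\{1\},\{0\}}(z)$.
\end{itemize}
This set is convex, because $c^{k'}Q(a,b)$ is a convex function of $(c,ca,cb)$. By (ii), the positive terms of \eqref{eq:Z} do not change when $z$ is replaced by $\bar z$. The negative terms are concave in $z$. Hence $Z(z)\le Z(\bar z)=c^dV(a,b)\le V/Q^{d/k'}$.

To prove \eqref{eq:supp}, let $|w|=1$. Take numbers $x_i,x_i'>0$ with $x_0^{k-1}+x_1^{k-1}=x_0'^{k-1}+x_1'^{k-1}=2u$, and put
\[s_{ii'}=w_{ii'}\min(1,\,x_i/y_i,\,x'_{i'}/y'_{i'}),\qquad a_{ii'}=s_{ii'}^{k-1}\qquad(i,i'\in\{0,1\}).\]
The row and column sums of $s$ are at most $x_i$ and $x'_{i'}$. So there is a probability vector $z$ on labels with $z_{1-i,1-i'}=a_{ii'}$, under which $\ell=1-i$ has probability $x_i^{k-1}$ and $\ell'=1-i$ has probability $x_i'^{k-1}$. Write $a_{00},a_{11}=a\pm\delta$ and $a_{01},a_{10}=b\pm\delta'$. Then $\bar z=z(a,b)$, and (ii) is equivalent to
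\[x_0^{k-1}=u+(\delta+\delta')/2,\qquad x_0'^{k-1}=u+(\delta-\delta')/2 .\]
The right sides are continuous in $(x_0^{k-1},x_0'^{k-1})$ and lie in $[u/2,3u/2]$. By Brouwer's theorem we may assume that (ii) holds.

Let $\widetilde Q=1-\sum_i(x_i^k+x_i'^k)+\sum s_{ii'}^k$. The function $\psi_c(\delta)=(c+\delta)^{k'}+(c-\delta)^{k'}-2c^{k'}$ is even and convex in $\delta$, and decreasing in $c$. Therefore
\[\widetilde Q-Q(a,b)=\psi_a(\delta)+\psi_b(\delta')-\psi_u\big(\tfrac{\delta+\delta'}2\big)-\psi_u\big(\tfrac{\delta-\delta'}2\big)\ge0,\]
and so $z/\widetilde Q^{1/k'}\in\cK$.

Finally, $b(y,x)=y^k-kx^{k-1}y+(k-1)x^k$ is nonnegative and homogeneous of degree $k$. Since $\sum_{i'}w_{ii'}^k\le y_i^k$, and similarly for columns, the choice of $s$ gives $\sum b(w_{ii'},s_{ii'})\le\sum b(y_i,x_i)+\sum b(y'_i,x'_i)$. This says that $\cQ(w)+(k-1)\widetilde Q\le k\langle w,z\rangle$. The \textsc{am--gm} inequality yields $\cQ(w)^{1/k}\widetilde Q^{1/k'}\le\langle w,z\rangle$.\qed

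\subsection{Proof of Lemma~\ref{lem:interp}}
A \emph{structure} is a family of disjoint $k$-sets of half-edges (the clauses), together with a label on every other half-edge. Let $J_\tau$ count the labels $\tau$. For $\lambda\ge0$ and $\zeta\in(0,\infty)^9$, give a structure the weight
\[\big(\lambda(k-1)!\,N^{1-k}\big)^{\#\text{clauses}}\prod_\tau\zeta_\tau^{J_\tau}.\]
Let $e^{NF(\lambda,\zeta)}$ be the total weight, averaged over literals and allowed sets, of the structures for which both instances are satisfiable. In this proof $\E$ refers to the corresponding normalized measure.

A \emph{cavity} is a half-edge with the label $o=(\varnothing,\varnothing)$. Its \emph{status} in an instance is $i$ if it has value $i$ in every solution, and $*$ otherwise. Let $w_{ii'}$ be the number of cavities with statuses $(i,i')$, divided by $N\zeta_o$. A cavity can be relabeled $\tau$ without losing satisfiability exactly when $\tau$ does not contradict its statuses. If $k$ cavities have a common status $0$ or $1$ in one instance, they cannot be made a clause. Hence, with $\mathbf1_\tau$ the unit vector,
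\begin{equation}\label{eq:der}
\partial_{\zeta_\tau}F=\E\langle w,\mathbf1_\tau\rangle\in[0,1/\zeta_o],\qquad \partial_\lambda F\le\E\cQ(w)/k .
\end{equation}

Fix a small $\eps>0$ and a large $R=R(\eps)$. For $\lambda\in[0,1]$ define
\[M(\lambda)=\max\Big\{F\big(\lambda,(1-\lambda)rz+h\big)-(1-\lambda)\frac{r^{k'}}{k'}-\frac{|h-\eps\mathbf1|^2}{\eps^2}:\ z\in\cK,\ r\in[0,R],\ h\in[\tfrac\eps2,\infty)^9\Big\}.\]
We show that $M'\le o(1)$ almost everywhere. Consider a maximizer at some $\lambda<1$. By \eqref{eq:der}, the first-order condition in $h$ gives $\eps\le h_\tau\le3\eps/2$. The second-order condition gives $\partial^2_{\zeta_\tau}F\le2\eps^{-2}$, and so
\begin{equation}\label{eq:var}
\Var J_\tau=\E J_\tau+N\zeta_\tau^2\,\partial^2_{\zeta_\tau}F=O_\eps(N).
\end{equation}
The pairs $(rz,r)$ range over a convex set. The first-order condition in this pair and \eqref{eq:supp} therefore give
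\begin{equation}\label{eq:foc}
\langle\E w,rz\rangle-r^{k'}/k'=\max_{\tilde z\in\cK}\langle\E w,\tilde z\rangle^k/k\ge\cQ(\E w)/k .
\end{equation}
By the envelope theorem, \eqref{eq:der} and \eqref{eq:foc}, it remains to prove that
\begin{equation}\label{eq:jensen}
\E\cQ(w)\le\cQ(\E w)+o(1).
\end{equation}

Let $O$ be a polynomial in $w$. Turning a label $\tau$ into a cavity shows that
\[\frac{\E[J_\tau O]}{N\zeta_\tau}=\E\bigg[\frac1{N\zeta_o}\sum_{e}O(\text{structure with $e$ relabeled }\tau)\bigg],\]
where $e$ ranges over the cavities that accept $\tau$. Relabeling removes one cavity, and otherwise only changes statuses from $*$ to $0$ or $1$, in the instances that $\tau$ constrains. Suppose that such changes cannot decrease $O$. Then the right side is at least $\E[\langle w,\mathbf1_\tau\rangle O]-o(1)$. By \eqref{eq:var} the left side is $\E\langle w,\mathbf1_\tau\rangle\,\E O+o(1)$. Thus
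\[\Cov(O,\langle w,\mathbf1_\tau\rangle)\le o(1).\]

Also $\Var|w|=o(1)$ by \eqref{eq:var}. Let $1\le q<k$ and $i,i'\in\{0,1\}$. For $\tau=(1-i,1-i')$ we have $\langle w,\mathbf1_\tau\rangle=|w|-y_i-y'_{i'}+w_{ii'}$. Taking $O=w_{ii'}^q$ gives
\[\Cov(w_{ii'}^q,w_{ii'})\le\Cov(w_{ii'}^q,y_i)+\Cov(w_{ii'}^q,y'_{i'})+o(1).\]
For $\tau=(1-i,\varnothing)$ we have $\langle w,\mathbf1_\tau\rangle=|w|-y_i$, and only the first instance changes. So we may take $O=w_{ii'}^q$ or $O=y_i^q-w_{i0}^q-w_{i1}^q$. This gives
\[\Cov(w_{ii'}^q,y_i)\ge-o(1),\qquad \sum_{i'\in\{0,1\}}\Cov(w_{ii'}^q,y_i)\le\Cov(y_i^q,y_i)+o(1),\]
and similarly for $y'$. Every bounded random variable $Y$ satisfies $\E Y^k-(\E Y)^k=\sum_{q=1}^{k-1}(\E Y)^{k-1-q}\Cov(Y^q,Y)$. Since $\E w_{ii'}\le\min(\E y_i,\E y'_{i'})$, these inequalities give
\[\sum_{i,i'}\big(\E w_{ii'}^k-(\E w_{ii'})^k\big)\le\sum_i\big(\E y_i^k-(\E y_i)^k\big)+\sum_i\big(\E y_i'^k-(\E y'_i)^k\big)+o(1).\]
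This proves \eqref{eq:jensen}, and hence $M(\lambda)\le M(0)+o(1)$.

We have $F(0,\zeta)=d^{-1}\log Z(\zeta)$, and $Z$ is homogeneous of degree $d$. So $M(0)\le d^{-1}\log\max_\cK Z-1/k'+o_\eps(1)$, where the last term vanishes as $\eps\to0$. For $\lambda=j/m$, take $r=1$, $z=z^0$ and $h=\eps\mathbf1$, and keep only the structures with $j$ clauses. Stirling's formula gives
\[\big(\lambda(k-1)!N^{1-k}\big)^j\,\frac{N!\,(1-\lambda)^{N-kj}}{k!^j\,j!\,(N-kj)!}=e^{-\lambda N/k'+o(N)}.\]
Therefore $M(\lambda)\ge N^{-1}\log W_j(z^0)-1/k'-o(1)$. Let $n\to\infty$ and then $\eps\to0$.\qed

\section{Proof of Proposition~\ref{prop:near}}\label{sec:covers}
Fix an admissible $x$. Put $\rho=1-f$ and $\Lambda=\log(1-p)+\Phi(d,x)$. An \emph{instance} now consists of $j$ clauses, a pin in $\{0,1,\varnothing\}$ at each vertex, and a label in $\{0,1,\varnothing\}$ on each remaining half-edge. Let $\nu_j$ be the measure on instances in which the clauses and pins are random as before and the labels $0,1,\varnothing$ have weights $(u,u,1-2u)/Q_1^{1/k'}$. Thus $\nu_m$ is the law of $G$ with random pins.

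Let $\xi\in\{0,1,*\}^n$. Call a vertex, and its half-edges, \emph{free} if $\xi_v=*$ and \emph{rigid} otherwise. A clause \emph{forces} a half-edge to $1-i$ if all its other half-edges have value $i$. We call $\xi$ a \emph{cover} if the set of values demanded of $v$ by its pin, its labels and its forcing clauses is $\{\xi_v\}$ for rigid $v$, and is empty for free $v$.

A clause is \emph{open} if it does not contain both values $0$ and $1$. In a cover, an open clause has at least two free half-edges. A \emph{choice} is a free vertex together with a value for it. Let $e\ne e'$ be free half-edges of a clause in which no half-edge has value $1-i$. Draw an arc from the choice that gives $e$ the value $i$ to the choice that gives $e'$ the value $1-i$. Paths may not use the same clause twice in succession. Let $\out(\ell)$ be the set of choices reachable from $\ell$, including $\ell$. Call $\ell$ \emph{bad} if a nontrivial path leads from $\ell$ back to its own vertex. A cover is \emph{good} if
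\begin{itemize}
\item each of $0,1$ is taken by $\rho n/2$ vertices and by $\rho N/2$ half-edges, up to an error $n^{2/3}$;
\item $\sum_\ell|\out(\ell)|^2\le C_0n$, and at most $n^{2/3}$ choices are bad.
\end{itemize}
Here $C_0$ is a large constant.

Select two free half-edges in each open clause, and require that they alone complete the clause. This is a $2$-\textsc{sat} formula $\Psi$ whose implications follow the arcs. Delete the clauses at vertices that have a bad choice. Then no choice implies its negation, so $\Psi$ becomes satisfiable. Moreover, a set of choices extends to a solution unless one of them implies the negation of another.

\begin{lemma}\label{lem:survive}
Let $\xi,\xi'$ be good covers of two instances. Independently with probability $\eps\le\frac12$, give each vertex an extra pin of uniform value in the first instance, and of the same (respectively, the opposite) value in the second. Then both instances are nearly satisfiable with probability at least
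\[\exp\big(-\eps\rho n+\eps H/2-C\eps^2n-o(n)\big),\]
where $H$ counts the vertices that are rigid in both covers with equal (respectively, opposite) values.
\end{lemma}

\begin{lemma}\label{lem:first}
$\nu_m(\text{a good cover exists})\ge e^{n\Lambda-o(n)}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:survive}]
The probabilities that the extra pin at a vertex contradicts $\xi$ or $\xi'$ sum to $\eps(\rho n-H/2)+o(n)$. Condition on no such contradiction. The vertices still receive extra pins independently, each with probability at most $\eps$. At most $Cn$ pairs of vertices are joined by a path. By Harris's inequality, no such pair receives two pins with probability at least $(1-\eps^2)^{Cn}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:first}}
\paragraph{The planted model.}
A random \emph{vertex configuration} consists of literals, a pin, and $d$ independent \emph{warnings} in $\{0,1,\varnothing\}$ with law $(u,u,1-2u)$, conditioned on not demanding both values of the vertex. The \emph{message} on a half-edge is the value demanded of it by the pin and the other warnings, or $*$ if there is none. A random \emph{clause configuration} consists of $k$ independent messages in $\{0,1,*\}$ with law $(x,x,\ph)$, conditioned on being neither all $0$ nor all $1$. It sends the warning $1-i$ to a position whose $k-1$ companions all have message $i$, and sends $\varnothing$ otherwise.

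The \emph{type} of a half-edge is its message together with its warning. By the definition of $\omega$, both configurations give the type the same law $\mu$. This law is the product of $(x,x,\ph)$ and $(u,u,1-2u)$ on non-conflicting pairs, divided by $Q_1$. A vertex configuration has no pin and no warning with probability $f$.

Choose $n$ vertex configurations and $m$ clause configurations, with counts within $O(1)$ of their expectations and with the same number of half-edges of each type. Rounding errors can be absorbed by the clause configurations $(i,*,\dots,*)$, $i\in\{0,1,*\}$. Order the configurations uniformly, and match the half-edges uniformly within types. Call the resulting law $\P^*$. Let $\xi$ record the value demanded at each vertex.

Let $I_j$ be the instance that keeps the first $j$ clauses and uses the warnings as labels on the other half-edges. Since $k\ge3$, a clause sends a warning exactly when it forces that half-edge. So $\xi$ is a cover of every $I_j$, and $(I_j,\xi)$ determines all vertex configurations. W.h.p., for all $j$, the type counts outside the first $j$ clauses are within $n^{2/3}$ of $(N-kj)\mu$. On this event $\mathcal T$,
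\begin{equation}\label{eq:dens}
\P^*(\mathcal T,\ I_j=I,\ \xi=\xi_0)\le e^{-n\Lambda+o(n)}\,\nu_j(I).
\end{equation}
Indeed, the probability of the vertex configurations and of the first $j$ clause configurations is at most $n^{O(1)}$ times its value under independent sampling. Given these, the matching of the first $j$ clauses has probability $e^{o(n)}\frac{(N-kj)!}{N!}\prod_e\mu(\text{type of }e)^{-1}$, with the product over their half-edges. The weights of the messages and warnings on these half-edges cancel. The normalizing constants that remain are $Q_1^{(k-1)j}\big((1-p)V_1(u,0)\big)^{-n}$, and \eqref{eq:Phi} gives \eqref{eq:dens}.

Now explore $\out(\ell)$ in $I_m$. After the first step, a choice leads through $d-1$ clauses. Each of their $k-1$ other positions receives an arc with probability $\ph(1-x)^{k-2}/(1-2u)+o(1)$. By (A1) the exploration is dominated by a subcritical branching process with bounded offspring. So $|\out(\ell)|$ has exponential tails, and the expected number of bad choices is $o(n^{2/3})$. For large $C_0$, the cover $\xi$ is therefore good in $I_m$, and hence in all $I_j$, with probability at least $\frac12$.

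By \eqref{eq:dens} with $j=m$, it suffices to find a property that $\xi$ has with probability bounded below, and that at most $e^{o(n)}$ good covers of any one instance can have.

\paragraph{The case \eqref{eq:UP}.}
Run unit propagation from the pins. On the limiting tree, let $y$ be the probability that a message in $\{0,1\}$ has not been derived after a given number of rounds. One further round replaces $y$ by the left side of \eqref{eq:UP}, so $y\to0$. Hence w.h.p.\ unit propagation derives all but $o(n)$ of the rigid values of $\xi$. An instance has at most $e^{o(n)}$ covers with this property.

For the rest of the proof we assume the other alternative in (A3).

\paragraph{Nearby covers.}
A \emph{stopping set} is a set $S$ of unpinned rigid vertices such that every clause of $I_m$ that forces a half-edge at $S$ has another half-edge at $S$. If $\xi'$ is a cover of $I_j$, then $S(\xi')=\{v:\xi_v\ne*,\ \xi'_v\ne\xi_v\}$ is a stopping set. We claim that for some $\eta>0$, w.h.p.\ all stopping sets of size at most $\eta n$ have size $o(n)$.

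Call a vertex \emph{simple} if it is unpinned and has exactly one warning. Among the other $k-1$ positions of a forcing clause, the expected number at simple vertices is $(k-1)(d-1)\ph x^{k-2}/(1-2u)\le B$. This stays below some $B'<1$ while $O(\eta n)$ half-edges are exposed.

Suppose a stopping set $S$ with $|S|\le\eta n$ has $s\ge1$ vertices that are not simple. From two forced half-edges at each of them, pass through the forcing clause to a vertex of $S$. Continue in the same way as long as that vertex is simple and new. This gives $2s$ chains with some total number $l$ of simple vertices, and each chain ends at one of $s+l$ known vertices. The expected number of such configurations is at most
\[\sum_{s\le\eta n}\binom nsC^s\sum_{l\ge0}\binom{l+2s}{2s}B'^{\,l}\Big(\frac{C(s+l)}n\Big)^{2s}\le\sum_{1\le s\le\eta n}\Big(\frac{C's}n\Big)^s=o(1).\]
So all vertices of $S$ are simple. For any fixed $L$, each of them either starts a chain of $L$ distinct simple vertices or lies within distance $L$ of a cycle of length at most $L$. The expected number of such vertices is at most $CB'^Ln+o(n)$. This proves the claim.

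\paragraph{Distant covers.}
Let $\xi,\xi'$ be good covers of one instance with $|S(\xi')|\ge\eta n$. Let $H$ be the number of vertices at which they have opposite rigid values. Consider $v\in S(\xi')$ that is free in $\xi'$. It has no pin or label, so some clause forces it in $\xi$. If that clause avoids the $H$ opposite vertices, then it contains another half-edge that is free in $\xi'$, at a vertex $v'\in S(\xi')$. It then gives an arc of $\xi'$ from $(v',\xi_{v'})$ to $(v,\xi_v)$. Following such arcs backwards, we reach one of at most $dH$ exceptional vertices, or a bad choice. By Cauchy--Schwarz,
\[\eta n\le H+\big((dH+n^{2/3})\,C_0n\big)^{1/2}.\]
Thus $H\ge cn$. Let $\mathcal A_j$ be the set of instances with $j$ clauses that have two good covers with $H\ge cn$.

Apply Proposition~\ref{prop:two} with $(a_0,b_0)=(u,0)$ and identical pins, adding extra opposite pins at rate $\eps$. The extra pins change $V$ linearly in $\eps$, and they multiply $V(u,0)$ by $1-\eps\rho$. Since $(u,0)$ is the only maximizer of $F_1$, the bound is $\Lambda-\eps\rho+o(\eps)$. Comparing with Lemma~\ref{lem:survive} for a small fixed $\eps$ gives
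\begin{equation}\label{eq:far}
\nu_j(\mathcal A_j)\le e^{n(\Lambda-c')}\qquad\text{for all $j$ and large $n$.}
\end{equation}

\paragraph{Isolation.}
Say that $\xi$ is \emph{isolated} in $I_j$ if every good cover of $I_j$ is within Hamming distance $\delta_nn$ of $\xi$, where $\delta_n\to0$ slowly. This holds for $j=0$, since $I_0$ has only one cover. Work on the event that $\mathcal T$ holds, $\xi$ is good, and the claim on stopping sets holds. Suppose that $j$ is the first index at which $\xi$ is not isolated. Two good covers have nearly the same number of rigid vertices, so some good cover $\xi'$ has $|S(\xi')|\ge\eta n$. Hence $I_j\in\mathcal A_j$.

Given $I_j$, there are only $e^{o(n)}$ possibilities for $\xi$. Indeed, $I_j$ and the $k$ warnings of the $j$th clause determine $I_{j-1}$, in which $\xi$ is good and isolated. By \eqref{eq:dens} and \eqref{eq:far}, a first failure at $j$ has probability at most $e^{-c'n+o(n)}$. Summing over $j$, we find that $\xi$ is good and isolated in $I_m$ with probability at least $\frac12-o(1)$. An instance has at most $e^{o(n)}$ isolated good covers.\qed

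\subsection{The second moment}\label{sec:second}
For each $G$ and each set of pins that admits a good cover, fix one such cover. Let $\mathfrak m=\mathfrak m_G$ be the resulting sub-probability measure on covers when the pins are random. By Lemma~\ref{lem:first}, its expected mass is at least $e^{n\Lambda-o(n)}$. Let $s_v=1,-1,0$ for $\xi_v=0,1,*$ respectively, and let $r_v=|s_v|-\rho$. For two covers put
\[K_1=\sum_vs_vs'_v,\qquad K_2=\sum_vr_vr'_v .\]
The number of vertices with equal rigid values is $(\rho^2n+K_1+K_2)/2+o(n)$.

Apply Proposition~\ref{prop:two} with $j=m$ and independent pins, adding extra equal pins at rate $4t$. The extra pins multiply $V(u^2,u^2)$ by $1-4t(\rho-\rho^2/4)$. By (A2), the bound is at most $2\Lambda-4t(\rho-\rho^2/4)+Ct^2$. Comparing with Lemma~\ref{lem:survive} gives, for small $t>0$,
\[\E\iint e^{t(K_1+K_2)}\,d\mathfrak m\,d\mathfrak m\le e^{n(2\Lambda+Ct^2)+o(n)}.\]
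Both $K_i$ are positive semidefinite kernels, so all their mixed moments under $\mathfrak m\otimes\mathfrak m$ are nonnegative. The same bound therefore holds for the integral of $\cosh(tK_i)$. Hence for each fixed $r>0$,
\begin{equation}\label{eq:tail}
\E\,(\mathfrak m\otimes\mathfrak m)(|K_i|\ge rn)\le e^{n(2\Lambda-cr^2)+o(n)}.
\end{equation}

Give a parity constraint on $v,v'$ with bit $\beta$ the weight
\[1+\frac{(-1)^\beta s_vs_{v'}}\rho+\frac{r_vr_{v'}}{\rho(1-\rho)} .\]
This is $2/\rho$ if both vertices are rigid and obey the constraint, $1/(1-\rho)$ if both are free, and $0$ otherwise. Its mean is $1+o(1)$. The mean of the product of its values for two covers is at most $1+C(K_1^2+K_2^2)/n^2+o(1)$. Let $Y$ be the $\mathfrak m$-integral of the product of the weights of $\eps n$ constraints. We restrict this integral to those $\xi$ that extend to an assignment violating $o(n)$ clauses and constraints. For small $\eps$, \eqref{eq:tail} gives $\E Y^2\le e^{2n\Lambda+o(n)}$.

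Now fix a good cover and tilt the constraints by their weights. Those not already obeyed are uniform constraints between free vertices. Add them to $\Psi$, and explore the implications of a uniform choice. Each new constraint leads to a uniform choice, whose out-set has bounded mean size. So the exploration is subcritical for small $\eps$, and it revisits a vertex with probability $o(1)$. Thus w.h.p.\ only $o(n)$ choices imply their own negation, and deleting the clauses and constraints at their vertices leaves a satisfiable formula. It follows that $\E Y\ge e^{n\Lambda-o(n)}$, and so $\P(Y>0)\ge e^{-o(n)}$.

Consider the minimum, over assignments, of the number of violated clauses and constraints plus the distance from $[0.45N,0.55N]$ of the number of half-edges of value $1$. Since $\rho>0.92$, this minimum is $o(n)$ when $Y>0$. It changes by at most $2$ when two half-edges are exchanged, or when one literal or constraint is changed. By Azuma's inequality it is therefore $o(n)$ w.h.p.

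Finally, suppose that the constraints are consistent. Reassign each component of the constraint graph that contains a violated constraint. This graph is subcritical, so w.h.p.\ only $o(n)$ vertices change. The result is balanced and violates $o(n)$ clauses. This proves Proposition~\ref{prop:near}.\qed

\section{Proof of Proposition~\ref{prop:switch}}\label{sec:switch}
The sequence $X_t$ is nondecreasing, and $X_0\ge1$ if $G$ has no solution. By Markov's inequality it suffices to prove that
\begin{equation}\label{eq:time}
\sum_{t\ge0}\P(1\le X_t\le\delta n)\le C\delta^{1/3}n .
\end{equation}
We will exchange the positions of half-edges in clauses. Half-edges keep their literals, so this does not affect which assignments are balanced.

Given an assignment, call a half-edge \emph{spare} if its clause is satisfied and contains another half-edge of the same value. Consider a balanced assignment that violates at most $2\delta n$ clauses. For each value it has at least $0.4N-m-2k\delta n\ge N/20$ spare half-edges. Put $c_0=3^{1-k}/20$. Call $t$ \emph{fragile} if, with probability greater than $c_0/2$, deleting the clauses of $k$ independent uniform half-edges lowers $X_t$.

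\paragraph{Fragile times.}
Let $t$ be fragile with $X_t\le\delta n$. Choose distinct uniform half-edges $e_1,\dots,e_k,e_1',\dots,e_k'$, and exchange each $e_i$ with $e_i'$ to obtain $G'$. With probability bounded below, the $e_i$ lie in distinct clauses whose deletion lowers $X_t$. Fix an optimal assignment for the instance with these clauses deleted. With probability bounded below, the $2k$ clauses involved are distinct and each $e_i'$ is as follows. It is spare and of value opposite to $e_i$ if the clause of $e_i$ is violated, and it has the same value as $e_i$ otherwise. In that case $X_t(G')<X_t(G)$.

The exchange is a measure-preserving involution. An assignment that gives $e_i$ and $e_i'$ equal values for all $i$ violates equally many clauses in $G$ and in $G'$. So the $k$ parity constraints that express these equalities raise $X_t(G')$. Their law has bounded density with respect to $k$ fresh constraints. Therefore
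\[\sum_t\P(X_t\le\delta n,\ t\text{ fragile})\le C\sum_t\P(X_t<\delta n,\ X_{t+k}>X_t)\le Ck(\delta n+1).\]

\paragraph{Other times.}
Fix $1\le r\le\delta n$ and $l=\lceil(n/r)^{2/3}\rceil$. Suppose that $X_t=X_{t+l}=r$ and that $t$ is not fragile. Fix an assignment that is optimal at time $t+l$. Choose a uniform clause $c$ and distinct uniform half-edges $e_1,\dots,e_k$ outside it. Exchange them with the $k$ half-edges of $c$ to obtain $G'$. With probability at least $c_0r/(2m)$, all of the following hold:
\begin{itemize}
\item $c$ is violated, say with common value $i$;
\item $e_1$ is spare with value $1-i$, the others have value $i$, and their clauses are distinct;
\item deleting the clauses of $e_1,\dots,e_k$ does not lower $X_t$.
\end{itemize}
The first two conditions give $X_{t+l}(G')\le r-1$, and the third gives $X_t(G')\ge r-1$. The third also shows that the former half-edges of $c$ have equal values in every optimal assignment of $G'$ at time $t$. Otherwise that assignment would violate at most $r-1$ clauses of $G$ outside the deleted ones.

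This exchange is again a measure-preserving involution. After it, the former half-edges of $c$ form a uniform $k$-tuple outside a uniform clause of $G'$. Call two vertices equivalent if their sum is constant on the optimal assignments at time $t$. Let $\beta_1,\beta_2,\dots$ be the class sizes divided by $n$, and put $h_t=\frac12\sum\beta_i^2$. A uniform $k$-tuple lies in one class with probability $\sum\beta_i^k\le(2h_t)^{3/2}$; this is where $k\ge3$ is used. Each later parity constraint excludes all these assignments with probability $h_t$. Hence
\[\P(X_t=X_{t+l}=r,\ t\text{ not fragile})\le\frac{Cn}r\,\E\big[h_t^{3/2}(1-h_t)^l;\,X_t=r-1\big]\le\frac{Cn}{r\sqrt l}\,\P(X_t=r-1<X_{t+1}).\]
The last probabilities sum over $t$ to at most $1$. At most $l$ times $t$ have $X_t=r<X_{t+l}$. So the expected number of non-fragile times with $X_t=r$ is at most $C(n/r)^{2/3}$. Summing over $r\le\delta n$ proves \eqref{eq:time}.\qed

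\section{Proof of Proposition~\ref{prop:adm}}\label{sec:adm}
For each $k$ we use one value of $x$ for all degrees, and compare with a real reference degree $D$. Write $F_i^t,V_i^t,\omega_t$ for the quantities with $d$ replaced by a real number $t$. We will need $t=D$ and the integers $2\le t\le D$.

For $k=3,4$, the pair $(x,D)$ is given in Table~\ref{tab:par}, and $\omega_D=0.786\ldots$ and $0.800\ldots$ respectively. For $k\ge5$, the pair $(x,D)$ solves \eqref{eq:BP} and $\Phi(D,x)=0$, so that $\omega_D=1$ and $F_1^D=F_2^D$.

For $k=5,6,7$, solve \eqref{eq:BP} for $d$ as a function of $x$. Then $\Phi$ is positive at the left end of the interval in Table~\ref{tab:par} and negative at the right end, with absolute values above $5\cdot10^{-5}$. We take a zero $x$ in that interval. By Table~\ref{tab:main}, $D\ge\lceil d_\star(k)\rceil-1$ for $k\le7$.

For $k\ge8$ take $D=d_\star(k)$ and $x=x(k,D)$. The bounds quoted from \cite{CKS} give $Du\le k\log2$, $\ph\le2^{1-k}$ and
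\[\ph\le(1-x)e^{-(D-1)u}\le2^{-k}\,\frac{1+\ph}2\,\exp\big((4k\log2+2)2^{-k}+k(k-1)\ph\log2\big).\]
Applying this twice gives $\ph\le\frac58\,2^{-k}$.

In all cases $u<\frac14$ and $f<0.073$, and $\omega_d<1$ for $d<d_\star(k)$. Moreover, $B$ is at most $0.93$, $0.70$, $0.61$, $0.41$, $0.27$ for $k=3,\dots,7$, and at most $0.23$ for $k\ge8$. This gives (A1).

Table~\ref{tab:par} also fixes auxiliary constants $a_0,h,\eta$. Its last columns record evaluations of elementary functions defined below, rounded in the safe direction. These were computed by hand, and each can be checked from the displayed formulas.

\begin{table}[ht]\centering\small
\begin{tabular}{|c|c|c|c|c|c|}\hline
$k$&$x$&$D$&$a_0$&$h$&$\eta$\\\hline
3&$.45$&6&--&$u$&$.036$\\
4&$.4815$&19&$.41^3$&$.075$&$.005$\\
5&$(.49017,.49018)$&$\approx52.5$&$.63u$&$.631u$&$.008$\\
6&$(.49545,.49546)$&$\approx129.5$&$.55u$&$.551u$&$.019$\\
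7&$(.49784,.49785)$&$\approx306.4$&$.5u$&$.501u$&$.01$\\
$\ge8$&$x(k,D)$&$d_\star(k)$&$.5u$&$.501u$&$k2^{-k-2}$\\\hline
\end{tabular}

\medskip
\begin{tabular}{|c|c|c|c|c|c|c|}\hline
$k$&left of \eqref{eq:M} $\le$&$A_{\min}\ge$&$M_0^2\le$&$P_k(y)$&$\Theta(0+)\le$&$\Theta(y_0)\le$\\\hline
3&$.155$&$.158$&$.46$&$.002$&--&--\\
4&$.095$&$.097$&$.49$&$.006-.017y+.059y^2$&$.95$&$.98$\\
5&$.0451$&$.0453$&$.62$&$.156-.299y+.064y^2+.034y^3$&$.83$&$.991$\\
6&$0$&$.019$&$.67$&$.356-.52y$&$.57$&$.91$\\
7&$0$&$.008$&$.71$&$.54-.61y-.1y^2$&$.38$&$.85$\\\hline
\end{tabular}
\caption{Parameters and numerical bounds for Section~\ref{sec:adm}.}\label{tab:par}
\end{table}

The function $F_2^t$ is symmetric in $a$ and $b$, and $V_1^t(a,b)-V_1^t(b,a)=2(1-\omega_t)(g_+^t-g_-^t)$. So it suffices to consider maximizers with $a\ge b$, and we assume this from now on. Write $a=s^{k-1}$, $b=s'^{k-1}$ and $\sigma=(1-4x^k)/(2-4u)$.

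\begin{lemma}\label{lem:crit}
Every maximizer of $F_1^t$ or $F_2^t$ satisfies $s+s'\le\sigma$.
\end{lemma}

\begin{lemma}\label{lem:low}
If $a+b\le h$ and $(a,b)\ne(u^2,u^2)$, then $F_2^t(a,b)<0$. The Hessian of $F_2^t$ at $(u^2,u^2)$ is negative definite.
\end{lemma}

\begin{lemma}\label{lem:high}
For $k\ge4$, a maximizer of $F_1^D$ with $a\ge a_0$ equals $(u,0)$.
\end{lemma}

\begin{lemma}\label{lem:convex}
Let $k\ge4$ and $t<D$. Suppose that $(a,b)$ maximizes $F_i^t$, with $(a,b)\ne(u,0)$ if $i=1$, and $a\ge a_0$ if $i=2$. Then $F_i^t(a,b)<(t/D)F_i^D(a,b)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:adm}]
For $k=3$ we have $h=u$, so Lemma~\ref{lem:low} gives (A2). The left side of \eqref{eq:UP} increases with $d$. For $d=6$ it is at most $\frac29y(2-y)\big(1.702+1.625\,y(2-y)\big)\le\frac29\cdot4.4\,y<y$. This gives (A3).

Let $k\ge4$. By Lemma~\ref{lem:crit} and convexity, a maximizer with $s\le s_0$, where $s_0\ge\sigma/2$, has $a+b\le s_0^{k-1}+(\sigma-s_0)^{k-1}$. This is at most $h$ when $s_0^{k-1}=a_0$. So every maximizer has $a+b\le h$ or $a\ge a_0$. For $k\ge5$, Lemmas~\ref{lem:low} and \ref{lem:high} now give $F_1^D=F_2^D\le0$ on $\Delta$.

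For $k=4$ and $t=19$, write $R_\bullet=(g_\bullet/g_+)^{19}$. By \eqref{eq:Phi}, $F_1<F_2$ exactly when
\[1-\frac{V_1}{V_2}=\frac{(1-\omega)(2R_--\omega R_{**})}{2+2R_--4\omega R_*+\omega^2R_{**}}\quad\text{exceeds}\quad1-e^{-\Phi(19,x)}=0.03255\ldots\]
At a maximizer with $s\le.41$ we have $a+2b\le.0707$. Hence $R_-\ge.198$, $R_*\ge.052$ and $R_{**}\le.023$, and the fraction exceeds $.0335$. So $F_1<F_2\le0$ there, by Lemma~\ref{lem:low}. With Lemma~\ref{lem:high}, this shows that $(u,0)$ is the only maximizer of $F_1$.

A maximizer with $a+b>h$ has $s\ge.42$. Hence $R_-\le.18$, $R_*\le.08$ and $R_{**}\ge.025$, and the fraction is below $.0321$. So $F_2<F_1\le0$ there. Thus $(u^2,u^2)$ is the only maximizer of $F_2$. This proves (A2) and (A3) for $(k,d)=(4,19)$.

In the remaining cases $d<D$. The maxima of $F_1^d$ and $F_2^d$ are nonnegative, while $F_1^D,F_2^D\le0$. By Lemma~\ref{lem:convex}, $(u,0)$ is the only maximizer of $F_1^d$, and every maximizer of $F_2^d$ has $a+b\le h$. Lemma~\ref{lem:low} completes the proof.
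\end{proof}

\subsection{Proof of Lemma~\ref{lem:crit}}
Write $V_i^t=2G_+g_++2G_-g_--4G_*g_*+G_{**}g_{**}$, where $G_\bullet$ is $g_\bullet^{t-1}$ times the appropriate power of $\omega_t$. Then $G_{**}\le G_*\le\min(G_+,G_-)$. Put
\[N_\pm=G_\pm-2G_*+G_{**},\qquad W=2(1-2u)(G_++G_-)-4(1-3u)G_*+(1-4u)G_{**}>0 .\]
We have $V=W+2aN_++2bN_-$ and $Q=1-4x^k+2as+2bs'$. Also $\partial_aF=2t(N_+/V-s/Q)$ and $\partial_bF=2t(N_-/V-s'/Q)$.

At a maximizer, $a\,\partial_aF\ge0$ and $b\,\partial_bF\ge0$. Adding these gives $Q/V\le(1-4x^k)/W$. Hence
\begin{equation}\label{eq:crit}
s\le(1-4x^k)N_+/W\quad\text{if }a>0,\qquad s'\le(1-4x^k)N_-/W\quad\text{if }b>0,
\end{equation}
with equality when $a+b<u$. Now $W-2(1-2u)(N_++N_-)=(4-4u)G_*-(3-4u)G_{**}\ge0$, which proves the lemma if $b>0$. If $b=0$, then $s\le x<\sigma$.\qed

\subsection{Proof of Lemma~\ref{lem:low}}
Let $C_t(y)=\frac12\big((1+y)^t+(1-y)^t\big)$, and put
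\begin{gather*}
E=\frac{(a+b)/2-u^2}{(1-u)^2},\quad O=\frac{a-b}{2(1-u)^2},\quad X=\frac E{1+E},\quad Y=\frac O{1+E},\\
\gamma_1=1+2\kappa,\quad\gamma_2=(1+\gamma_1)^2-1,\quad\delta=1-(1-f\gamma_1)^2,\\
c=(1+f)\sqrt{1+\eta},\quad\nu=\frac c{1-\delta},\quad L=1+(1-\delta)E .
\end{gather*}
Since $b\ge0$, we have $Y\le(1-\theta^2)X+\theta^2$. The normalized function $\widehat V=V_2^t/V_2^t(u^2,u^2)$ satisfies
\[\frac{\widehat V}{(1+E)^t}=(1+f)^2C_t(Y)-2f(1+f)(1+\gamma_1X)^t+f^2(1+\gamma_2X)^t .\]

\paragraph{Step 1: removing the negative term.}
We claim that
\begin{equation}\label{eq:maj}
\widehat V\le\tfrac12\big((L+cO)^t+(L-cO)^t\big).
\end{equation}
The function $(C_t(y)-1)/y^2$ is nondecreasing, and $c\ge1-\delta X$. So the right side of \eqref{eq:maj}, divided by $(1+E)^t$, is at least $(1-\delta X)^t+c^2(1-\delta X)^{t-2}(C_t(Y)-1)$. It therefore suffices to show that
\begin{equation}\label{eq:S}
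\big(C_t(Y)-1\big)\big((1+f)^2-c^2(1-\delta X)^{t-2}\big)\le S(X),
\end{equation}
where $S(X)=(1-\delta X)^t-(1+f)^2+2f(1+f)(1+\gamma_1X)^t-f^2(1+\gamma_2X)^t$. Note that $S(0)=S'(0)=0$. For $X\le0$, the left side of \eqref{eq:S} is nonpositive, and $S''>0$ because $2f(1+f)\gamma_1^2>f^2\gamma_2^2$.

For $X>0$ let $\xi=(t-2)X$, and let $\xi_0$ be the value of $(D-2)X$ at $a+b=h$. By Bernoulli's inequality, $S''(X)\ge t(t-1)A(\xi)$ for the concave function
\[A(\xi)=\delta^2(1-\delta\xi)+2f(1+f)\gamma_1^2(1+\gamma_1\xi)-f^2\gamma_2^2\Big(1+\frac{\gamma_2\xi}{D-2}\Big)^{D-2}.\]
Hence $S(X)\ge\binom t2X^2A_{\min}$, where $A_{\min}=\min\{A(0),\,2\int_0^1(1-\tau)A(\tau\xi_0)\,d\tau\}$.

Put $y(\xi)=(1-\theta^2)\xi+(D-2)\theta^2$. Then $Y/X\le y(\xi)/\xi$, and $C_t''(Y)\le t(t-1)\cosh((t-2)Y)$. The second factor in \eqref{eq:S} is at most $(1+f)^2(\delta(1+\eta)\xi-\eta)$. In all our cases $\eta\ge\delta(D-2)\theta^2/7$, which makes $(\delta(1+\eta)\xi-\eta)\,y(\xi)^2/\xi^2$ increasing wherever it is positive. So \eqref{eq:S} follows from $A_{\min}>0$ and
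\begin{equation}\label{eq:M}
2(1+f)^2\,\frac{\cosh y(\xi_0)-1}{\xi_0^2}\,\big(\delta(1+\eta)\xi_0-\eta\big)\le A_{\min}.
\end{equation}
For $k\le7$ see Table~\ref{tab:par}. For $k\ge8$ we have $\xi_0\le.1765k$ and $\delta\le1.26\cdot2^{-k}$, so the left side of \eqref{eq:M} is negative. Also $A>0$ on $[0,\xi_0]$, because $f\gamma_2^2e^{\gamma_2\xi_0}\le5.9e^{-.152k}<2$. This proves \eqref{eq:maj}.

\paragraph{Step 2: reduction to one variable.}
Let $D'=D/(D-1)$ and $M=\tanh\big((D-1)\artanh(cO/L)\big)$. Then $M\le M_0$, where $M_0$ is the value at $(a,b)=(h,0)$. The bounds on $M_0$ in Table~\ref{tab:par} and below give $\nu M_0\le1$. By \eqref{eq:maj}, monotonicity of power means and duality of norms,
\[\widehat V^{1/t}\le\frac{L+McO}{C_{D'}(M)^{1/D'}} .\]
H\"older's inequality with weights $(1-4x^k,2,2)$, applied to $(1,a,b)$ and $(1,x^2(1+\nu M),x^2(1-\nu M))$, gives
\[(Q/Q_1^2)^{1/k'}\ge\frac{L+McO}{\big(1+4x^{2k}Q_1^{-2}(C_k(\nu M)-1)\big)^{1/k}} .\]
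We will show that on $[0,M_0]$,
\begin{equation}\label{eq:dual}
C_{D'}(M)^{k/D'}-1-4x^{2k}Q_1^{-2}\big(C_k(\nu M)-1\big)\ge c'M^2\qquad\text{for some }c'>0.
\end{equation}
This gives $F_2^t\le-c''O^2$ with $c''>0$. On the line $O=0$ we have $\widehat V^{1/t}\le L$, and $L$ is the tangent at $E=0$ to the function $(Q/Q_1^2)^{1/k'}$, whose second derivative is positive. The mixed derivative vanishes at $(u^2,u^2)$ by symmetry. The lemma follows.

For $k\le7$, put $e=1/(D-1)$ and $y=M^2$. All coefficients in the binomial series of $C_{D'}$ are nonnegative, and $k/D'\ge2$. Hence
\[\frac{C_{D'}(M)^{k/D'}-1}{key/2}\ge1+\frac{(k-D')e}4\,y+\sum_{j\in\{4,6,8\}}\frac{2y^{j/2-1}}{j(j-1)}\prod_{i=1}^{j-2}\Big(1-\frac ei\Big).\]
Comparing coefficients shows that the left side of \eqref{eq:dual} is at least $P_k(y)\,key/2$, with $P_k$ as in Table~\ref{tab:par}. Each $P_k$ is positive on $[0,M_0^2]$.

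For $k\ge8$ we have $M_0\le\tanh(.18k)$. Let $I(M)=\frac{1+M}2\log(1+M)+\frac{1-M}2\log(1-M)$. By Jensen's inequality, $C_{D'}(M)^{k/D'}-1\ge kI(M)/D$. Next use $D\le2^{k-1}k\log2$, $1+\nu M\le(1+M)(1+\nu)/2$ and $(1-\ph)^2(1+\nu)/2\le1+\eta/4$. They give
\[J(M):=\frac{4Dx^{2k}}{kQ_1^2}\big(C_k(\nu M)-1\big)\le\bar J(M):=\Big(1+\frac{k^2}{7\cdot2^k}\Big)\Big(\frac{1+M}2\Big)^k\log2 .\]
It suffices to show that $J/I$ is bounded away from $1$.

On $(0,.8]$ we have $I\ge M^2/2+M^4/12$. The ratio of $J$ to this polynomial is increasing, and at $M=.8$ it is below $.88$. On $[.8,\tanh(.18k)]$ we have $I\ge.368$ and $I'\le.18k$, so $\bar J/I$ is increasing. At the right endpoint put $q=(1-M)/2=1/(1+e^{.36k})$. There
\[I\ge\log2-q(.36k+1.06),\qquad \bar J\le\big(1-q(.81k-.68)\big)\log2,\]
so $\bar J<I$ for $k\ge8$. This proves \eqref{eq:dual}.\qed

\subsection{Proof of Lemma~\ref{lem:high}}
Put $y=(u-a)/g_+\in[0,\kappa]$ and $\beta=b(1+y)/(1-2u)$. Then
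\begin{equation}\label{eq:ratios}
\frac{(g_-,\,g_*,\,g_{**})}{(1-\theta)g_+}=(1+y+\beta,\ 1-\kappa y+\beta,\ 1-\gamma_1y+2\beta).
\end{equation}
Let $P_-,P_*,P_{**}$ be the $(D-1)$st powers of these three numbers, so that $G_\bullet/G_+=\chi P_\bullet$. Let $y_0$ be the value of $y$ at $a=a_0$. Write $l=(D-1)y$ and $l_0=(D-1)y_0$. If $y=0$ then $(a,b)=(u,0)$. Suppose therefore that $0<y\le y_0$.

We first show that $b$ is small. Lemma~\ref{lem:crit} gives $s'\le.1$, and hence $\beta\le1.4b$ and $(D-1)\beta\le.03$. By \eqref{eq:crit} and convexity in $y$,
\[s'\le\sigma\,\frac{G_--G_*}{G_+-G_*}\le\frac{\sigma\chi e^{.03}(e^{l_0}-1+\kappa l_0)}{1-\chi e^{.03}}\cdot\frac y{y_0}\le.07\,\frac y{y_0}.\]
The constant is at most $.065$ for $k=4$ and at most $.05$ for $k\ge5$. Since $y_0\ge2^{-k-1}$, it follows that $\beta\le1.4\,(.07)^{k-1}(y/y_0)^2\le y^2/2$. Consequently $a+b<u$, $P_-\le e^l$ and $P_*\le1$. Also $1-P_{**}\le U:=1-(1-\gamma_1y)^{D-1}\le\gamma_1l$.

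Since $a+b<u$, the first inequality in \eqref{eq:crit} is an equality. With $T=(1-4x^k)(x/s-1)$ and $R=(\ph+T)/x$, it rearranges to
\[T=\ph\big[2(1-2u)(P_--1)+(4u+2R)(P_*-1)+(1+R)(1-P_{**})\big].\]
Therefore
\[T(1-\ph\gamma_1l/x)\le\ph\big[2(1-2u)(e^l-1)+(1+\ph/x)U\big].\]
Now $(x/s)^{k-1}=(1+y)/(1-y/\kappa)$. Expanding to second order gives
\[\frac xs-1\ge\frac{y}{(k-1)\theta}\Big(1+\Big(\frac{k'}{2\theta}-1\Big)y\Big).\]
So we reach a contradiction once we show that
\[\Theta(y):=\frac{(k-1)\theta\,\ph\,\big[2(1-2u)(e^l-1)+(1+\ph/x)U\big]/y}{(1-4x^k)\big(1+(\frac{k'}{2\theta}-1)y\big)\big(1-\ph\gamma_1l/x\big)}<1\qquad\text{on }(0,y_0].\]
The numerator is convex in $y$, and the denominator is concave and positive. It thus suffices to check $y\to0$ and $y=y_0$.

For $k\le7$ see Table~\ref{tab:par}. For $k\ge8$, the bounds $\ph\le\frac582^{-k}$ and $(D-1)\theta\le.699k$ give $\Theta(0+)\le.3$. They also give $l_0\le.351k$ and $y_0/\theta\ge\frac12$, and then $\Theta(y_0)\le1.25(k-1)e^{-.342k}/.604<.95$.\qed

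\subsection{Proof of Lemma~\ref{lem:convex}}
Fix $(a,b)$. Let $r_\bullet$ be $g_\bullet$ divided by its value at $(u,0)$ if $i=1$, and by its value at $(u^2,u^2)$ if $i=2$. Up to a term linear in $\tau$,
\[F_i^\tau=\log(p_++p_--p_*+p_{**}),\qquad p_\bullet=c_\bullet r_\bullet^\tau .\]
Here $(c_+,c_-,c_*,c_{**})$ equals $(1+f,2f,4f,f)$ for $i=1$, and $(\frac{(1+f)^2}2,\frac{(1+f)^2}2,2f(1+f),f^2)$ for $i=2$. In particular $F_i^0=0$. So it suffices to prove strict convexity in $\tau\in[0,D]$.

We will see that $r_+\ne r_-$. Write $\log r_*=(1-\lambda)\log r_++\lambda\log r_-$, and suppose that
\begin{equation}\label{eq:cs}
(1-\lambda)^2p_*/p_++\lambda^2p_*/p_-<1 .
\end{equation}
By Cauchy--Schwarz, for every real $z$,
\[p_*(\log r_*-z)^2<p_+(\log r_+-z)^2+p_-(\log r_--z)^2,\]
and also $p_*<p_++p_-$. So $\log r_\bullet$ has positive variance under the signed weights. This is the required convexity.

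We have $p_*/p_-\le2$, because $g_*\le g_-$ and $\omega_\tau\le1$. By Lemma~\ref{lem:crit}, $b\le(\sigma/2)^{k-1}$. With \eqref{eq:ratios} this gives $p_*/p_+\le2\chi(1-\theta)(1+\beta)^D\le\frac15$; the worst case is $k=4$, where the bound is $.195$. Hence \eqref{eq:cs} holds whenever $-\frac12\le\lambda\le\frac35$.

For $i=1$ we have $y>0$ and $\lambda=\log(1-\kappa y+\beta)/\log(1+y+\beta)$, where $0\le\beta\le(1+\kappa)y$ and $y\le\kappa<.15$. Thus $\lambda\ge-2\kappa$. If $q=\beta-\kappa y$ is positive, then $q\le y$ and $(1+q)^{5/3}\le1+q+y\le1+y+\beta$. So $\lambda\le\frac35$.

For $i=2$ we have $a\ge u/2$, and $b\le10^{1-k}\le u/50$ by Lemma~\ref{lem:crit}. Then $|\log(r_*/r_+)|\le\max(2\kappa y,\beta)\le.15u/g_+$, while $|\log(r_-/r_+)|\ge.48u/g_+$. So $|\lambda|<\frac12$.\qed

\end{document}
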